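\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\bX}{\mathbf X}

\begin{document}

\title[On Artin's Conjecture: Small Degrees at Odd Primes]{On Artin's Conjecture: Counterexamples of Small Degree at Odd Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quartic form in $20$ variables without a non-trivial $3$-adic zero is constructed, which answers a question of Heath-Brown. It is also shown that for every prime $p\ge5$ Artin's conjecture fails over $\Q_p$ for a system of forms whose degree is smaller than $p$.
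\end{abstract}
\maketitle

\section{Introduction}
Let $p$ be a prime and let $F_1,\dots,F_r\in\Q_p[x_1,\dots,x_n]$ be forms of degrees $d_1,\dots,d_r$. Artin's conjecture~\cite{Artin}, in its version for systems, predicts that the equations
\begin{align*}
F_1=\dots=F_r=0
\end{align*}
have a non-trivial solution in $\Q_p$ whenever $n>d_1^2+\dots+d_r^2$.

For one quadratic form this is classical, and for one cubic form it was proved by Lewis~\cite{Lewis}. Lang~\cite{Lang} established the analogue over $\F_p((t))$ in full, and Ax and Kochen~\cite{AxKochen} deduced that for given degrees the conjecture can fail for finitely many primes only. That it does fail was discovered by Terjanian~\cite{Ter1}, who found a quartic form in $18$ variables without a non-trivial $2$-adic zero, and later one in $20$ variables~\cite{Ter2}. Browkin~\cite{Browkin} gave counterexamples for every prime. Arkhipov and Karatsuba~\cite{ArkKar}, Lewis and Montgomery~\cite{LM} and Brownawell~\cite{Brownawell} showed that the number of variables in a counterexample can be almost exponential in the degree, and Hanine~\cite{Hanine} and Chakri and Hanine~\cite{CH} studied examples in which the obstruction is already visible modulo $p^2$.

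Much less is known about the primes at which the conjecture fails in a given small degree. Write $v_d(p)$ for the largest number of variables in a form of degree $d$ over $\Q_p$ which has only the trivial zero. In the first degree with a counterexample, Heath-Brown~\cite{HB1} proved $v_4(3)\le128$, and $v_4(p)\le312$ for all odd $p$, while Dumke~\cite{Dumke} obtained $v_4(2)\le3191$. For odd $p$, however, no lower bound beyond the trivial $v_4(p)\ge16$ was available, and Heath-Brown~\cite[Question 3]{HB2} asked whether there is a quartic counterexample for any $p\neq2$. The first theorem shows that there is one.

\begin{Theorem}\label{single}
For every odd prime $p$ there is a form of degree $2(p-1)$ in $(p+2)(p-1)^2$ variables which has no non-trivial zero in $\Q_p$. In particular, $v_4(3)\ge20$. Explicitly, if
\begin{align*}
A(\bx)=x_1^2+\dots+x_8^2+3x_9^2+3x_{10}^2,\qquad B(\bx)=x_1^4+\dots+x_8^4+6x_9^4+6x_{10}^4,
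\end{align*}
then the quartic form
\begin{align}\label{quartic}
A(\bx)^2+A(\bx')^2+3^4B(\bx)+3^6B(\bx')
\end{align}
in the $20$ variables $\bx,\bx'$ has no non-trivial zero in $\Q_3$.
\end{Theorem}

For systems, Wooley~\cite{Wooley} showed that the conjecture fails at every prime even for two additive forms of suitable large and unequal degrees. More recently, Li found three cubic forms in $28$ variables without a non-trivial common $2$-adic zero (see Dietmann and Wooley~\cite[Section 1]{DW}). All published counterexamples, for one form or for several, appear to contain a form of degree at least $p$. This left open whether the condition $p>\max d_i$ is enough for the conclusion of the theorem of Ax and Kochen. It is not enough, for any prime $p\ge5$.

\begin{Theorem}\label{system}
Let $p\ge5$ be a prime, and let $r\ge6$ if $p\ge7$ and $r\ge8$ if $p=5$. Then there are $r$ forms of degree $p-1$ in $r(p-1)^2+1$ variables which have no non-trivial common zero in $\Q_p$.
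\end{Theorem}

If the degrees are allowed to differ, then for half of the primes two forms suffice, and there are counterexamples among additive systems as well.

\begin{Theorem}\label{pair}
Let $p=3e+1$ be a prime.
\begin{enumerate}
\item There are two forms, of degrees $2e$ and $3e$, in $13e^2+1$ variables which have no non-trivial common zero in $\Q_p$.
\item There are eleven additive forms, six of degree $e$, three of degree $2e$ and two of degree $3e$, in $36e^2+3e$ variables which have no non-trivial common zero in $\Q_p$.
\end{enumerate}
\end{Theorem}

The sums of the squares of the degrees in Theorem \ref{pair} are $13e^2$ and $36e^2$. Thus the conjecture fails for one quartic form over $\Q_3$, for eight quartic forms in $129$ variables over $\Q_5$, and for a quartic and a sextic form in $53$ variables over $\Q_7$. The present paper does not decide whether a single form of degree less than $p$ can be a counterexample. In particular, single quartic forms at the primes $p\ge5$ are not covered.

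All proofs are elementary and self-contained. They use two known ideas: the classical construction of forms in $d^2$ variables from norm forms, and the observation underlying~\cite{ArkKar,LM,Brownawell} that combinations of power sums count the units among the variables modulo a power of $p$. Section \ref{levels} sets up the norm forms, and Section \ref{congruences} collects three lemmata on congruences. Section \ref{strategy} explains where the additional variables come from. Theorems \ref{single}, \ref{system} and \ref{pair} are then proved in Sections \ref{secsingle}, \ref{secsystem} and \ref{secpair}, which can be read independently of each other.

\section{Norm Forms and Levels}\label{levels}
The purpose of this section is to pass from insoluble congruences to insoluble equations in many more variables. Throughout the paper $p$ is an odd prime and
\begin{align*}
k=p-1.
\end{align*}
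The $p$-adic valuation is denoted by $v$, with $v(0)=\infty$, and for $\bx\in\Q_p^n$ one puts $v(\bx)=\min_iv(x_i)$.

\begin{Definition}
A vector $\bx\in\Q_p^n$ is \textit{primitive} if $v(\bx)=0$. A system of forms is \textit{anisotropic} if its only common zero in $\Q_p$ is the trivial one.
\end{Definition}

For $d\ge1$ fix a form $N_d\in\Z[t_1,\dots,t_d]$ of degree $d$ whose reduction modulo $p$ is the norm form of $\F_{p^d}$ over $\F_p$ with respect to some basis. Its value at a primitive vector is a unit, and therefore
\begin{align}\label{norm}
v(N_d(\bt))=d\,v(\bt)\qquad(\bt\in\Q_p^d).
\end{align}

\begin{Definition}
Let $L$ be a set of integers which are pairwise incongruent modulo $d$. The \textit{norm form with levels} $L$ is the form
\begin{align*}
N_{d,L}=\sum_{l\in L}p^lN_d(\bt_l)
\end{align*}
of degree $d$ in $d|L|$ variables, where the $\bt_l$ are disjoint sets of variables. For empty $L$ it is $0$.
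\end{Definition}

Every occurrence of a form $N_{d,L}$ in the constructions below has its own variables, which appear nowhere else.

\begin{Lemma}\label{level}
The value of $N_{d,L}$ at a non-zero vector is non-zero, and its valuation is congruent modulo $d$ to an element of $L$.
\end{Lemma}
\begin{proof}
By \eqref{norm}, a summand with $\bt_l\neq\mathbf0$ has finite valuation congruent to $l$ modulo $d$. These valuations are distinct, so the least of them is the valuation of the sum.
\end{proof}

In the next lemma it is important that the coefficients need not be integral.

\begin{Lemma}\label{padding}
Let $G_1,\dots,G_r\in\Q_p[x_1,\dots,x_n]$ be forms of degree $d\ge2$ such that at every primitive vector at least one of them takes a value of valuation $0$. Then there is an anisotropic system of $r$ forms of degree $d$ in $n+rd(d-1)$ variables.
\end{Lemma}
\begin{proof}
Consider a common zero of the forms $G_j(\bx)+N_{d,\{1,\dots,d-1\}}$ with $1\le j\le r$. If $\bx\neq\mathbf0$, one can rescale the zero so that $\bx$ is primitive. Then $v(G_j(\bx))=0$ for some $j$, whereas by Lemma \ref{level} the other summand is zero or has a valuation not divisible by $d$. This is impossible. Hence $\bx=\mathbf0$, and Lemma \ref{level} shows that the other variables vanish too.
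\end{proof}

\section{Congruences Modulo $p$ and $p^2$}\label{congruences}
Three auxiliary results are proved here. The first concerns the additive form
\begin{align*}
U(\bu)=u_1^k+\dots+u_{k-1}^k
\end{align*}
in $k-1=p-2$ variables.

\begin{Lemma}\label{count}
Let $g\in\Z_p$ and $\bu\in\Z_p^{k-1}$ satisfy $g+U(\bu)\equiv0\bmod p$. Then $g\not\equiv1\bmod p$. If moreover $g\equiv x^k\bmod p$ for some $x\in\Z_p$, then $x$ and all $u_i$ are divisible by $p$.
\end{Lemma}
\begin{proof}
Modulo $p$, the value $U(\bu)$ is the number of units among the $u_i$. This number lies between $0$ and $p-2$, which gives the first claim. In the second claim it follows that $x$ is not a unit, so that $U(\bu)\equiv0\bmod p$ and the number of units is $0$.
\end{proof}

\begin{Lemma}\label{hermite}
\leavevmode
\begin{enumerate}
\item Let $f\in\Z_p[X]$ and $c\in\Z_p$ with $f'(c)=0$. Then $f(x)\equiv f(c)\bmod p^2$ for all $x\equiv c\bmod p$.
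\item For $0\le m<p$ there is a polynomial $h\in\Z[X]$ of degree at most $2m+1$ such that $h(x)\equiv c\bmod p^2$ whenever $c\in\{0,\dots,m\}$ and $x\equiv c\bmod p$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The first part holds because $(X-c)^2$ divides $f(X)-f(c)$ in $\Z_p[X]$. For the second, note that the polynomials $(X-c)^2$ with $0\le c\le m$ generate pairwise comaximal ideals of $\Z_p[X]$. By the Chinese remainder theorem there is an $h\in\Z_p[X]$ with $h\equiv c\bmod(X-c)^2$ for all these $c$. Reduce $h$ modulo the monic polynomial $\prod_c(X-c)^2$, and replace its coefficients by rational integers congruent to them modulo $p^2$.
\end{proof}

The last lemma provides a form which forces a variable to split a given number $S$ into two parts of restricted size.

\begin{Lemma}\label{split}
Let $1\le m<M\le k$. There is a form $g_{m,M}\in\Z[x,s,z]$ of degree $k$ with the following properties.
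\begin{enumerate}
\item One has $g_{m,M}(x,0,0)=x^k$.
\item If $a\in\{0,\dots,p-1\}$ and $S\in\{0,\dots,M\}$ satisfy $g_{m,M}(a,S,1)\not\equiv1\bmod p$, then $a\le m$ and $0\le S-a\le M-m$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $0\le c\le m$ consider the hypergeometric weights
\begin{align*}
\lambda_c(s)=\binom Mm^{-1}\binom sc\binom{M-s}{m-c}
\end{align*}
as polynomials in $s$. Their coefficients are $p$-integral, since $M<p$. For $0\le j\le m$, the relation $\binom cj\binom sc=\binom sj\binom{s-j}{c-j}$ and Vandermonde's identity give
\begin{align*}
\sum_{c=0}^m\binom cj\lambda_c(s)=\binom Mm^{-1}\binom{M-j}{m-j}\binom sj,
\end{align*}
and for $j>m$ the sum on the left is zero. The power $c^j$ is a linear combination of $\binom c0,\dots,\binom cj$ with coefficients independent of $c$. Hence $\mu_j(s)=\sum_cc^j\lambda_c(s)$ has degree at most $j$ for every $j\ge0$, and $\mu_0=1$. It follows that
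\begin{align*}
\sum_{c=0}^m\lambda_c(s)(x-c)^k=x^k+\sum_{j=1}^k(-1)^j\binom kj\mu_j(s)x^{k-j}
\end{align*}
has total degree $k$. Homogenise this polynomial with the variable $z$, and replace the coefficients in the sum over $j$ by rational integers congruent to them modulo $p$. The resulting form $g_{m,M}$ has the first property.

By Fermat's little theorem and $\mu_0=1$, the value $g_{m,M}(a,S,1)$ is congruent to $1$ if $a>m$, and to $1-\lambda_a(S)$ if $a\le m$. As $S$ and $M-S$ are non-negative integers, $\lambda_a(S)$ vanishes unless $a\le S$ and $m-a\le M-S$. This proves the second property.
\end{proof}

\section{Strategy}\label{strategy}
The following informal account of the three constructions is not needed for the proofs. A form of degree $d$ has $d$ levels, and a norm form puts $d$ variables on each of them. To exceed Artin's bound, one needs a group of variables which is larger than the norm forms it displaces.

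For Theorem \ref{single} take $p=3$. If a sum of eight squares vanishes modulo $9$ at a primitive vector, then the corresponding sum of fourth powers has valuation exactly $1$. This uses both levels of a quadratic form and one level of a quartic form, which is worth $2+2+4=8$ variables, so nothing has been gained yet. However, two further variables can be placed on the second level of the quadratic form. They do no harm, because their contribution can be cancelled inside the quartic form, as $y^2\equiv y^4\bmod3$. Two such groups of ten variables fit into one quartic form.

For Theorem \ref{system} the counting of units modulo $p^2$ by the polynomial $2x^k-x^{2k}$ is not available, since its degree is too large. Instead, the least non-negative residues of $w$ and $-w$ are split into small parts by Lemma \ref{split}. This costs nothing, as each splitting congruence brings $k$ new variables with it. Small parts can be added up modulo $p^2$ by a polynomial of degree less than $k$, due to Lemma \ref{hermite}. Their sum is $p$ if $w$ is a unit and $0$ otherwise, so one obtains an expression of degree less than $k$ which is congruent to $w^k$. Two more congruences then make the terms of highest degree and those of lower degree contradict each other, and the homogenising variable is the one that is gained.

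For Theorem \ref{pair}, three power sums in $3p-1$ variables force each class of cubic residues to occur $0$, $p$ or $2p$ times. One class is therefore missing, and this allows a combination of the three power sums to be evaluated modulo $p^2$. The outcome does not depend on which class is missing, which leaves room for $p-2$ further variables.

\section{Single Forms of Degree $2(p-1)$}\label{secsingle}
This section proves Theorem \ref{single}. For a block $\bX=(x_1,\dots,x_{p^2-1},y_1,\dots,y_{p-1})$ of $(p+2)k$ variables put
\begin{align*}
A(\bX)=\sum_{i=1}^{p^2-1}x_i^k+p\sum_{j=1}^{p-1}y_j^k,\qquad B(\bX)=\sum_{i=1}^{p^2-1}x_i^{2k}+2p\sum_{j=1}^{p-1}y_j^{2k}.
\end{align*}

\begin{Lemma}\label{AB}
If $\bX$ is primitive and $A(\bX)\equiv0\bmod p^2$, then $v(B(\bX))=1$.
\end{Lemma}
\begin{proof}
Let $n$ be the number of units among the $x_i$. Then $n\equiv A(\bX)\equiv0\bmod p$. Suppose that $n=0$. As $k\ge2$, it follows that $\sum_jy_j^k\equiv0\bmod p$. There are only $p-1$ variables $y_j$, so none of them is a unit, and $\bX$ is not primitive. Hence $0<n<p^2$, and so $v(n)=1$.

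The number $2x^k-x^{2k}=1-(x^k-1)^2$ is congruent modulo $p^2$ to $1$ if $x$ is a unit and to $0$ if $p\mid x$. Furthermore, $2p(y^k-y^{2k})\equiv0\bmod p^2$ for every $y\in\Z_p$. Therefore
\begin{align*}
2A(\bX)-B(\bX)\equiv n\mod p^2,
\end{align*}
which gives $B(\bX)\equiv-n\bmod p^2$.
\end{proof}

Take $k$ blocks $\bX_0,\dots,\bX_{k-1}$ and a quadratic non-residue $\nu$ modulo $p$. With all sums restricted to $0\le i\le k-1$, define
\begin{align*}
P=\sum_{i\text{ even}}p^iA(\bX_i),\qquad Q=\sum_{i\text{ odd}}p^{i-1}A(\bX_i),\qquad R=\sum_ip^{2i}B(\bX_i).
\end{align*}

\begin{Lemma}\label{F}
The form $F=P^2-\nu Q^2+p^{2k}R$ is anisotropic.
\end{Lemma}
\begin{proof}
Suppose that $F$ vanishes at a primitive vector, and let $l$ be the least index for which $\bX_l$ is primitive. By the choice of $\nu$ one has
\begin{align}\label{even}
2\min(v(P),v(Q))=v(P^2-\nu Q^2)=2k+v(R).
\end{align}
In particular, $P\equiv Q\equiv0\bmod p^k$.

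The term $A(\bX_l)$ occurs in one of $P$ and $Q$, with the coefficient $p^{l'}$, where $l'=2\lfloor l/2\rfloor\le k-2$. In that sum the terms with $i<l$ are divisible by $p^k$, because $p$ divides $\bX_i$, and the terms with $i>l$ are divisible by $p^{l'+2}$. Hence $A(\bX_l)\equiv0\bmod p^2$, and Lemma \ref{AB} gives $v(B(\bX_l))=1$.

In $R$ the terms with $i<l$ are divisible by $p^{2k}$ and those with $i>l$ by $p^{2l+2}$. As $2l+1<2k$, it follows that $v(R)=2l+1$. This is odd, in contradiction to \eqref{even}.
\end{proof}

The form $F$ has degree $2k$ and $(p+2)k^2>(2k)^2$ variables. For $p=3$ and $\nu=-1$ it is the form \eqref{quartic}. This proves Theorem \ref{single}.

\section{Systems of Forms of Degree $p-1$}\label{secsystem}
This section proves Theorem \ref{system}, so let $p\ge5$. Put $m=(p-3)/2$ and write
\begin{align*}
k=m_1+\dots+m_q\qquad\text{with}\qquad1\le m_i\le m,
\end{align*}
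using $k=m+m+2$ and $q=3$ for $p\ge7$, and $k=1+1+1+1$ and $q=4$ for $p=5$. Let $M_i=m_i+\dots+m_q$.

Take variables $z$, $w$, $y$, and $x_i^+,x_i^-$ for $1\le i\le q-1$. For each of the two signs define the linear forms
\begin{align*}
s_i^\pm=\pm w-x_1^\pm-\dots-x_{i-1}^\pm\quad(1\le i\le q),\qquad x_q^\pm=s_q^\pm.
\end{align*}
The polynomial $h$ of Lemma \ref{hermite} has degree at most $2m+1=k-1$. Hence $H(x,z)=z^{k-1}h(x/z)$ is a form of degree $k-1$ with integer coefficients. Define two further forms of degree $k-1$ by
\begin{align*}
K=\frac1p\sum_{i=1}^q\left(H(x_i^+,z)+H(x_i^-,z)\right),\qquad f(y,z)=\sum_{j=0}^{k-1}y^jz^{k-1-j}.
\end{align*}
Finally, with $2q$ new sets $\bu_i^\pm$, $\bu'$, $\bu''$ of $k-1$ variables each, consider
\begin{align}\label{G}
\begin{split}
G_i^\pm&=g_{m_i,M_i}(x_i^\pm,s_i^\pm,z)+U(\bu_i^\pm)\qquad(1\le i\le q-1),\\
G'&=z^k+y\left(f(y,z)+K\right)+U(\bu'),\\
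G''&=w^k-zf(y,z)+U(\bu'').
\end{split}
\end{align}
These are $2q$ forms of degree $k$ in $3+2(q-1)+2q(k-1)=2qk+1$ variables. All of them except $G'$ have integer coefficients.

\begin{Definition}
A vector in $\Z_p^{2qk+1}$ is called \textit{admissible} if none of the forms \eqref{G} takes a value of valuation $0$ at it.
\end{Definition}

At an admissible vector one has $G_i^\pm\equiv G''\equiv0\bmod p$. If $K$ takes a value in $\Z_p$ there, then $G'\equiv0\bmod p$ as well. The cases $p\mid z$ and $p\nmid z$ are treated separately.

\begin{Lemma}\label{infinity}
An admissible vector with $p\mid z$ is not primitive.
\end{Lemma}
\begin{proof}
One has $G''\equiv w^k+U(\bu'')\bmod p$, so Lemma \ref{count} shows that $p$ divides $w$ and $\bu''$. In particular $p\mid s_1^\pm$. If $p\mid s_i^\pm$ for some $i<q$, then the first property in Lemma \ref{split} gives $G_i^\pm\equiv(x_i^\pm)^k+U(\bu_i^\pm)\bmod p$. By Lemma \ref{count}, $p$ divides $x_i^\pm$ and $\bu_i^\pm$, and hence also $s_{i+1}^\pm$. By induction, $p$ divides all $\bu_i^\pm$ and all $x_i^\pm$, including $x_q^\pm$.

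It follows that $v(K)\ge k-2>0$. Thus $0\equiv G'\equiv y^k+U(\bu')\bmod p$, and by Lemma \ref{count} the remaining variables $y$ and $\bu'$ are divisible by $p$.
\end{proof}

\begin{Lemma}\label{carry}
At an admissible vector with $z=1$ one has $K\in\Z_p$ and $K\equiv w^k\bmod p$.
\end{Lemma}
\begin{proof}
Let $S^\pm$ and $a_i^\pm$ be the least non-negative residues of $\pm w$ and $x_i^\pm$ modulo $p$. Put
\begin{align*}
S_i^\pm=S^\pm-a_1^\pm-\dots-a_{i-1}^\pm,
\end{align*}
so that $S_i^\pm\equiv s_i^\pm\bmod p$. One has $0\le S_1^\pm\le k=M_1$. Assume that $0\le S_i^\pm\le M_i$ for some $i<q$. Lemma \ref{count}, applied to $G_i^\pm$, gives $g_{m_i,M_i}(a_i^\pm,S_i^\pm,1)\not\equiv1\bmod p$. Therefore $a_i^\pm\le m_i$ and $0\le S_{i+1}^\pm\le M_{i+1}$ by Lemma \ref{split}. The induction ends with $0\le S_q^\pm\le m_q$, and so $a_q^\pm=S_q^\pm$. Altogether,
\begin{align*}
0\le a_i^\pm\le m\quad(1\le i\le q)\qquad\text{and}\qquad a_1^\pm+\dots+a_q^\pm=S^\pm.
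\end{align*}
Now Lemma \ref{hermite} gives $H(x_i^\pm,1)\equiv a_i^\pm\bmod p^2$, whence
\begin{align*}
pK\equiv S^++S^-\mod p^2.
\end{align*}
The right-hand side equals $0$ if $p\mid w$ and equals $p$ otherwise.
\end{proof}

\begin{Lemma}\label{affine}
There is no admissible vector with $p\nmid z$.
\end{Lemma}
\begin{proof}
Dividing such a vector by $z$, one can assume that $z=1$. By Lemma \ref{carry}, $K$ is then congruent to $0$ or $1$ modulo $p$, and $G'\equiv0\bmod p$. Lemma \ref{count} shows that
\begin{align*}
y\left(f(y,1)+K\right)\not\equiv0\mod p.
\end{align*}
In particular, $y$ is a unit. If $y\equiv1\bmod p$, then $f(y,1)\equiv k\equiv-1\bmod p$, and otherwise $f(y,1)=(y^k-1)/(y-1)\equiv0\bmod p$. As $f(y,1)\not\equiv-K$, the first alternative holds if $K\equiv0$ and the second if $K\equiv1$. In both cases $f(y,1)\equiv K-1\bmod p$, and Lemma \ref{carry} yields
\begin{align*}
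w^k-f(y,1)\equiv1\mod p.
\end{align*}
By Lemma \ref{count}, this contradicts $G''\equiv0\bmod p$.
\end{proof}

Lemmata \ref{infinity} and \ref{affine} show that no primitive vector is admissible. Hence Lemma \ref{padding} provides an anisotropic system of $2q$ forms of degree $k$ in
\begin{align*}
2qk+1+2qk(k-1)=2qk^2+1
\end{align*}
variables. For $r>2q$ one adds $r-2q$ copies of $N_{k,\{0,\dots,k-1\}}$, each of which is anisotropic in $k^2$ new variables. This proves Theorem \ref{system}.

\section{Pairs of Forms and Additive Systems}\label{secpair}
It remains to prove Theorem \ref{pair}. Let $p=3e+1$ be a prime, so that $p\ge7$ and $e$ is even. For a block $\bX=(x_1,\dots,x_{3p-1},\bu)$ of $4p-3=12e+1$ variables define additive forms of degrees $e$, $2e$ and $3e$ by
\begin{align*}
T_1(\bX)=\sum_{i=1}^{3p-1}x_i^e,\qquad T_2(\bX)=\sum_{i=1}^{3p-1}x_i^{2e},\qquad T_3(\bX)=2\sum_{i=1}^{3p-1}x_i^{3e}-5pU(\bu).
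\end{align*}

\begin{Lemma}\label{T}
The congruences $T_1(\bX)\equiv T_2(\bX)\equiv T_3(\bX)\equiv0\bmod p^2$ have no primitive solution.
\end{Lemma}
\begin{proof}
Take a solution in $\Z_p$ and put $y_i=x_i^e$. If $p\mid x_i$, then $p^2\mid y_i$, since $e\ge2$. Otherwise $y_i$ is congruent modulo $p$ to one of the three cube roots of unity $\zeta\in\Z_p$. Let $n_\zeta$ be the number of $i$ with $y_i\equiv\zeta\bmod p$. Then
\begin{align*}
\sum_\zeta n_\zeta\zeta^j\equiv0\mod p\qquad(j=1,2,3).
\end{align*}
The matrix $(\zeta^j)$ is invertible modulo $p$, so every $n_\zeta$ is divisible by $p$. As $\sum_\zeta n_\zeta<3p$, there are three cases.

Suppose that exactly one $n_\zeta$ is non-zero, so that $n_\zeta\in\{p,2p\}$. The polynomial $2\zeta X-X^2$ has no constant term, and its derivative vanishes at $\zeta$. Lemma \ref{hermite} gives
\begin{align*}
2\zeta T_1-T_2\equiv n_\zeta\zeta^2\not\equiv0\mod p^2,
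\end{align*}
which is impossible.

Suppose that exactly two of the $n_\zeta$ are non-zero. Then both are equal to $p$. Let $\eta$ be the root with $n_\eta=0$ and put $\varphi(X)=2X^3+3\eta X^2+6\eta^2X$. The derivative $6(X^2+\eta X+\eta^2)$ vanishes at the two other cube roots of unity. The sum of the values of $\varphi$ at all three roots is $6$, and $\varphi(\eta)=11$. By Lemma \ref{hermite} and $T_1\equiv T_2\equiv0\bmod p^2$, one obtains
\begin{align*}
2\sum_iy_i^3\equiv\sum_i\varphi(y_i)\equiv p(6-11)\mod p^2.
\end{align*}
Hence $T_3\equiv-5p(1+U(\bu))\bmod p^2$. As $p\neq5$, it follows that $1+U(\bu)\equiv0\bmod p$, which contradicts Lemma \ref{count}.

Consequently, all $n_\zeta$ vanish and $p$ divides every $x_i$. Then $T_3\equiv-5pU(\bu)\bmod p^2$, and Lemma \ref{count} shows that $p$ divides $\bu$ as well.
\end{proof}

For the first part of the theorem, let $L$ be the set of integers $l$ with $6\le l\le3e+3$ and $3\nmid l$. It has $2e-2$ elements, which are incongruent to each other and to $4$ and $5$ modulo $3e$. Let $A_2$ and $A_3$ be two copies of $N_{e,\{0,\dots,e-1\}}$, put $A_1=T_1(\bX)+N_{e,\{2,\dots,e-1\}}$, and define
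\begin{align*}
F_1=T_2(\bX)+N_{2e,\{2,\dots,2e-1\}},\qquad F_2=p^4T_3(\bX)+N_3(A_1,A_2,A_3)+N_{3e,L}.
\end{align*}
These forms have degrees $2e$ and $3e$, and the number of their variables is
\begin{align*}
(12e+1)+e(e-2)+2e^2+2e(2e-2)+3e(2e-2)=13e^2+1.
\end{align*}

\begin{Lemma}\label{two}
The pair $F_1,F_2$ is anisotropic.
\end{Lemma}
\begin{proof}
Consider a common zero, and let $R$ be the value of $N_3(A_1,A_2,A_3)+N_{3e,L}$. By \eqref{norm} and Lemma \ref{level}, the first summand is zero or has a valuation divisible by $3$, while the second is zero or has a valuation congruent modulo $3e$ to an element of $L$. Hence $v(R)$ is the minimum of the valuations of the two summands, and it is neither $4$ nor $5$.

Suppose that $\bX\neq\mathbf0$, and rescale the zero so that $\bX$ is primitive. Then the values $T_j=T_j(\bX)$ lie in $\Z_p$. From $F_1=0$ and Lemma \ref{level} one obtains $v(T_2)\ge2$. From $R=-p^4T_3$ one obtains $v(T_3)\ge2$ and $v(R)\ge6$. Thus $v(N_3(A_1,A_2,A_3))\ge6$, and $v(A_1)\ge2$ by \eqref{norm}. If $v(T_1)$ were $0$ or $1$, then $A_1-T_1$ would have the same valuation, which Lemma \ref{level} excludes. Hence $v(T_1)\ge2$ as well, in contradiction to Lemma \ref{T}.

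Therefore $\bX=\mathbf0$. Then $R=0$, so both of its summands vanish and $A_1=A_2=A_3=0$. Together with $F_1=0$, this shows that every norm form with levels in the construction takes the value $0$. By Lemma \ref{level} the zero is trivial.
\end{proof}

For the second part, take $3e$ blocks $\bX_0,\dots,\bX_{3e-1}$ and define
\begin{align}\label{additive}
F_{j,i}=\sum_{\substack{0\le l<3e\\ l\equiv i\bmod 6/j}}p^{\lfloor jl/3\rfloor}T_j(\bX_l)\qquad(j=1,2,3,\quad0\le i<6/j).
\end{align}
For each $j$ these are $6/j$ additive forms of degree $je$, and there are $3e(12e+1)=36e^2+3e$ variables in total.

\begin{Lemma}\label{eleven}
The system \eqref{additive} is anisotropic.
\end{Lemma}
\begin{proof}
Consider a non-zero vector. For each $l$ with $\bX_l\neq\mathbf0$ put $b_l=l+3e\,v(\bX_l)$, and let $\bX_l'=p^{-v(\bX_l)}\bX_l$ be the associated primitive vector. The integers $b_l$ are distinct, they satisfy $b_l\equiv l\bmod6$ because $e$ is even, and
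\begin{align*}
p^{\lfloor jl/3\rfloor}T_j(\bX_l)=p^{\lfloor jb_l/3\rfloor}T_j(\bX_l').
\end{align*}
Choose $l$ such that $b_l$ is minimal. By Lemma \ref{T} there is a $j$ with $v(T_j(\bX_l'))\le1$. In the form $F_{j,i}$ with $i\equiv l\bmod6/j$, the term with index $l$ then has valuation at most $\lfloor jb_l/3\rfloor+1$. The index $l'$ of any other non-zero term of this form satisfies $b_{l'}\ge b_l+6/j$, so that term has valuation at least $\lfloor jb_l/3\rfloor+2$. Hence $F_{j,i}\neq0$.
\end{proof}

Lemmata \ref{two} and \ref{eleven} together prove Theorem \ref{pair}.

\end{document}
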